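\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in,letterpaper]{geometry}
\usepackage{amssymb,amsthm,mathrsfs,enumitem}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathscr X}
\newcommand{\A}{\mathscr A}
\newcommand{\uu}{\mathbf u}
\newcommand{\ey}{\mathbf e_2}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Internal waves for arbitrary stratification]{Internal solitary waves and bores\\ for arbitrary stratification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the speeds at which monotone internal waves travel in a two-dimensional channel. The background density may be any positive nonincreasing function of height, and the current any function of bounded variation. These profiles define a long-wave speed $c_0$ and an extremal conjugate flow speed $c_*$. We prove that the Euler equations have a solitary wave or a bore at every speed in $(c_0,c_*]$. There is a solitary wave at almost every such speed and a bore at the greatest one, and the interval is sharp up to its left endpoint. The waves are weak solutions with bounded velocity, and they are allowed to overturn and to carry stagnant fluid. The proof rests on a velocity bound that is independent of the smoothness of the stratification.

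For piecewise smooth profiles, we show that the solitary waves broaden into a bore as their speed approaches $c_*$. For a fluid with any finite number of layers, the interfaces are real analytic away from finitely many straight lines, and solitary waves exist at all but a discrete set of speeds in the interval.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Omega:=\R\times(0,1)$ be a channel with rigid walls, filled with an ideal incompressible fluid of variable density. In a frame moving with it, a wave of speed $c$ is a solution of the steady Euler equations
\begin{equation}\label{euler}
\nabla\cdot(\varrho\,\uu\otimes\uu)+\nabla P=-g\varrho\,\ey,\quad
\nabla\cdot\uu=\nabla\cdot(\varrho\uu)=0\quad\text{in }\Omega,
\qquad \uu\cdot\ey=0\quad\text{on }\partial\Omega,
\end{equation}
that tends to $\varrho=\rho(y)$, $\uu=(U(y)-c,0)$ upstream, meaning as $x\to-\infty$. We assume only that
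\begin{equation}\label{H}\tag{H}
\rho\colon[0,1]\to(0,\infty)\text{ is nonincreasing},\qquad
U\text{ has bounded variation},\qquad c>\sup U.
\end{equation}
We normalize $\rho$ and $U$ to be right continuous and continuous at $1$, extend them to $\R$ by constants, and suppose that $\rho$ is not constant. Set
\[
a_c:=\rho\,(c-U)^2,\qquad \nu:=-d\rho,\qquad \bar p(t):=-g\int_0^t\rho(s)\,ds,
\]
and let $\Sigma_c(t)\subset\R^2$ be the segment joining the one-sided limits $(a_c,\rho)(t\pm)$. It is a single point unless $t$ is one of the countably many jumps of the profiles.

Our unknown is the upstream height $Y(x,y)$ of the streamline through $(x,y)$. This function remains single valued when the wave overturns.

\begin{definition}[Monotone waves]\label{def wave}
A \emph{monotone wave of elevation} with speed $c$ consists of a Lipschitz function $Y\not\equiv y$ on $\overline\Omega$, with $0\le Y\le y$ and $Y(x,1)=1$, and measurable functions $(\alpha,\varrho)\in\Sigma_c(Y)$, such that the following hold.
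\begin{enumerate}[label=\rm(\roman*)]
\item The equations \eqref{euler} are satisfied in the sense of distributions by $\varrho$ and
\[
\uu=(U(Y)-c)\,(Y_y,-Y_x),\qquad
P=\bar p(Y)+\tfrac12\alpha\,(1-|\nabla Y|^2)-g\varrho\,(y-Y).
\]
\item The displacement $\eta:=y-Y$ satisfies $\nabla\eta\in L^2((-\infty,0)\times(0,1))$.
\item For some $\ell\in\R\cup\{\infty\}$ we have $Y_x\le0$ in $\{x<\ell\}$. If $\ell$ is finite, $Y$ is even about $x=\ell$.
\end{enumerate}
When $\ell$ is finite we call $Y$ a \emph{solitary wave} with \emph{crest line} $x=\ell$. When $\ell=\infty$ we call it a \emph{bore}. In both cases its \emph{end state} is $V:=\lim_{x\to\ell}Y(x,\cdot)\not\equiv y$.
\end{definition}

The formula for $P$ is Bernoulli's law. The pair $(\alpha,\varrho)$ equals $(a_c,\rho)(Y)$ except where $Y$ takes a jump value. Almost everywhere on that set the fluid is at rest, and $(\alpha,\varrho)$ records which fluid it is.

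Large-amplitude bores were first constructed by Chen, Walsh, and Wheeler \cite{CWW}, for two homogeneous layers, by continuation from small amplitude. Their argument uses the explicit solution of the two-layer conjugate flow equations, and it ends at stagnation. For more general stratifications the available picture is numerical \cite{TEW,LW}. Solitary waves become faster as they grow, and unless they first break, they broaden into a bore that travels at the speed of a conjugate flow in the sense of Benjamin \cite{Ben}. The aim of this paper is to find the full range of speeds for every profile satisfying \eqref{H}, in a class of solutions where breaking is no obstruction.

\subsection{Statement of results}

The \emph{long-wave speed} is
\[
c_0:=\inf\Big\{c>\sup U:\ \int_0^1a_c\,(w')^2\,dy\ge g\int w^2\,d\nu\ \text{ for all }w\in H^1_0(0,1)\Big\}.
\]
On the set of cross-sectional states $\X:=\{Z\in H^1(0,1):0\le Z\le y,\ Z(1)=1\}$, define
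\begin{equation}\label{def E}
E_c(Z):=\int_0^1\min_{(\alpha,r)\in\Sigma_c(Z)}\Big[\frac\alpha2(Z'-1)^2-\Pi(y,Z,r)\Big]dy,
\qquad \Pi(y,t,r):=g\int_t^y(r-\rho(s))\,ds.
\end{equation}
Here $\Pi$ is the available potential energy, and $E_c$ is the flow force of a parallel flow relative to the upstream state $Z=y$. The \emph{extremal speed} is
\[
c_*:=\inf\{c>c_0:\ E_c\ge0\text{ on }\X\}\in[c_0,\infty).
\]
Both speeds are thus given by one-dimensional problems.

A sharp interface idealizes a thin pycnocline. We therefore call a monotone wave \emph{admissible} if it is a limit of classical waves for mollified profiles; see Definition~\ref{def admissible}.

\begin{theorem}[Range of speeds]\label{main}
Let $\rho$ and $U$ be as in \eqref{H}.
\begin{enumerate}[label=\rm(\alph*)]
\item\label{main all} \textup{(Existence)} For every $c\in(c_0,c_*]$ there is an admissible monotone wave of elevation with speed $c$.
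\item\label{main solitary} \textup{(Solitary waves)} For almost every $c\in(c_0,c_*)$ it can be taken to be a solitary wave.
\item\label{main bore} \textup{(Bore)} For $c=c_*>c_0$ it can be taken to be a bore. Its end state minimizes $E_{c_*}$ on $\X$.
\item\label{main sharp} \textup{(Sharpness)} Every admissible monotone wave of elevation has $c_0\le c\le c_*$. The upper bound holds without admissibility for every bore, and for every solitary wave that is $C^1$ near almost every point of its crest line.
\end{enumerate}
\end{theorem}

We say that the profiles are \emph{piecewise smooth} if there are levels $0=t_0<\dots<t_N=1$ such that $\rho$ and $U$ are smooth on each $(t_{j-1},t_j)$, up to the endpoints.

\begin{theorem}[Broadening]\label{broadening}
Suppose that the profiles are piecewise smooth and $c_*>c_0$. Let $Y^k$ be any admissible solitary waves whose speeds tend to $c_*$. After translating and passing to a subsequence, their crest lines recede to $x=+\infty$ and $Y^k$ converges locally uniformly to a bore with speed $c_*$.
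\end{theorem}

\subsubsection*{On the hypotheses}
The proofs never use that the factor $\rho$ in $a_c$ is the same function that multiplies $g$. Any weight of bounded variation with a positive lower bound will do. Hence the results also hold in the Boussinesq approximation. They hold for waves of depression too, with the corresponding value of $c_*$, by the reflection
\[
(y,\,Y,\,a_c(t),\,\rho(t))\longmapsto(1-y,\ 1-Y,\ a_c(1-t),\ \mathrm{const}-\rho(1-t)).
\]

The interval $(c_0,c_*]$ is nonempty for one of the two polarities whenever the quadratic coefficient of the associated KdV equation is nonzero. To see this, suppose that $c_0>\sup U$, as is always the case for constant $U$. Let $w\ge0$ be the long-wave mode, which is Lipschitz and satisfies $\int a_{c_0}(w')^2=g\int w^2d\nu$. If $Z$ is the inverse of $t\mapsto t+\eps w(t)$, then
\[
E_{c_0}(Z)=\frac{\eps^2}2\Big(\int_0^1\frac{a_{c_0}(w')^2}{1+\eps w'}\,dt-g\int w^2\,d\nu\Big)
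=-\frac{\eps^3}2\int_0^1a_{c_0}(w')^3\,dt+O(\eps^4).
\]
So $c_*>c_0$ for elevation if the last integral is positive, and for depression if it is negative.

\subsubsection*{On the solutions}
No sign is imposed on $Y_y$. Streamlines may overhang or close up, and a closed streamline carries the density and Bernoulli constant of the upstream streamline with the same value of $Y$. There may also be stagnant regions, as in the trapped core model of Helfrich and White \cite{HW}. For smooth profiles, the waves solve the Dubreil-Jacotin--Long equation classically wherever $Y>0$.

We do not prove that the waves are unique, or that they form a connected set. Nor do we decide whether solitary waves exist at the exceptional speeds in Theorem~\ref{main}\ref{main solitary}, where the construction may produce a bore instead.

\subsection{Layered fluids}

Call the fluid \emph{layered} if $\rho=\rho_j$ and $U=U_j$ are constant on each $(t_{j-1},t_j)$, with $\rho_1>\dots>\rho_N$. Write $a_j:=\rho_j(c-U_j)^2$. By Bernoulli's law, the fluids on both sides of the $j$-th interface can be at rest at a common point only at the height
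\[
h_j:=t_j+\frac{a_j-a_{j+1}}{2g(\rho_j-\rho_{j+1})}.
\]

\begin{theorem}[Layered fluids]\label{layered}
For a layered fluid, the waves in Theorem~\ref{main}\ref{main all}--\ref{main bore} can be chosen with the following properties.
\begin{enumerate}[label=\rm(\alph*)]
\item\label{layered reg} \textup{(Interfaces)} Almost everywhere, $(\alpha,\varrho)$ is one of the pairs $(a_j,\rho_j)$. Away from the crest line and the line $y=h_j$, the boundary between fluids $j$ and $j+1$ is locally a real-analytic arc. The flow is irrotational and analytic up to this arc on each side, and the pressure is continuous across it.
\item\label{layered finite} \textup{(Exceptional speeds)} In each compact subset of $(\sup U,\infty)$ there are only finitely many speeds at which the wave is not solitary.
\end{enumerate}
\end{theorem}

Consider in particular two layers at rest, the lower of depth $\lambda$. The bores of \cite{CWW} have speed $c_{\mathrm b}$ and downstream depth $\lambda_+$, where
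\[
c_{\mathrm b}^2=g\,\frac{\sqrt{\rho_1}-\sqrt{\rho_2}}{\sqrt{\rho_1}+\sqrt{\rho_2}},
\qquad \lambda_+=\frac{\sqrt{\rho_1}}{\sqrt{\rho_1}+\sqrt{\rho_2}}.
\]

\begin{corollary}[Two layers]\label{two layers}
If $\lambda<\lambda_+$, then $c_*\ge c_{\mathrm b}>c_0$, and solitary waves of elevation exist at all but finitely many speeds in $(c_0,c_*)$. If $\lambda$ is sufficiently small, then $c_*>c_{\mathrm b}$, so there are solitary waves and a bore that travel faster than $c_{\mathrm b}$.
\end{corollary}

The last statement is consistent with \cite{CWW}, where $c_{\mathrm b}$ is shown to be the only speed of a bore without stagnation.

Let us compare these results with earlier work. For smooth densities, finite-amplitude solitary waves were obtained by Bona, Bose, and Turner \cite{BBT}, Amick \cite{Am}, and Lankers and Friesecke \cite{LF}; the free surface case is treated in \cite{CWW18}. Turner \cite{Tu} reached two layers as a limit of smooth stratifications at small amplitude. Amick and Turner \cite{AT86} then found a global branch of two-layer solitary waves that either broadens or approaches a vertical tangent, and both broadening and overhanging were later computed by Turner and Vanden-Broeck \cite{TVB}. Small bores go back to \cite{AT89}. The limits of the global curves of \cite{CWW} are analyzed further in \cite{CWW25}, which proves that the slope of the elevation bores becomes unbounded. As far as we know, these works and their successors do not identify the range of speeds, and they give large-amplitude bores only for two homogeneous layers.

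\subsection{Idea of the proof}

If $x$ is regarded as time, a wave is the motion of a particle in the potential $-E_c$ with zero total energy. For $c>c_0$ the upstream state is a strict local minimum of $E_c$, and for $c<c_*$ it is not the global minimum. Half of a solitary wave should therefore be a path of least action from the upstream state to the rest of the set $\{E_c\le0\}$. This is the energy-constrained method of Alessio and Montecchiari \cite{AM,AMZ}. In Section~\ref{existence section} we carry it out for mollified profiles, and use Struwe's monotonicity argument \cite{St} to bound the width of the wave for almost every $c$. The required facts about $E_c$ are proved in Section~\ref{prelim section}.

The main difficulty is to remove the mollification. The vorticity of the approximate waves is unbounded and has no sign, and there may be infinitely many interfaces. This is dealt with in Section~\ref{estimates section}. The pressure satisfies a divergence form equation that contains no derivative of the profiles, and that is uniformly elliptic where the flow is fast. De Giorgi's method then bounds the velocity. The conjugate equation governs the streamline angle. It was used for homogeneous fluids by Hamel and Nadirashvili \cite{HN}, and here it gives an estimate of Sternberg--Zumbrun type \cite{SZ}. An argument on vertical lines turns this estimate into strong convergence of the velocity.

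Section~\ref{layered section} proves Theorems~\ref{broadening} and \ref{layered}. Away from the crest line our waves are local minimizers, so the theory of Alt, Caffarelli, and Friedman \cite{ACF} applies to their interfaces. Two quoted results are stated in Appendix~\ref{quoted}.

\section{Flow force and regularization}\label{prelim section}

\subsection{Flow force}

We write $Y(x)$ for $Y(x,\cdot)$, and introduce the pseudo-stream function $\psi$ and the quantity $T$ by
\[
\psi:=\Psi(Y),\qquad \Psi(t):=\int_0^t\sqrt{a_c(s)}\,ds,\qquad T(x):=\frac12\int_0^1\psi_x^2\,dy.
\]
The gradient of a Sobolev function vanishes almost everywhere on the preimage of a countable set. Hence $\nabla\psi=\sqrt\alpha\,\nabla Y$, the tensor $\varrho\,\uu\otimes\uu$ equals $(\psi_y,-\psi_x)\otimes(\psi_y,-\psi_x)$, and $\int_0^1\alpha Y_y\,dy=\int_0^1a_c\,dy$. For the same reason,
\begin{equation}\label{E psi}
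E_c(Z)=\int_0^1\Big[\frac12\big(\Psi(Z)'\big)^2+\min_{(\alpha,r)\in\Sigma_c(Z)}\Big(\frac\alpha2-\Pi(y,Z,r)\Big)-a_c(y)\Big]dy.
\end{equation}
The minimum is a lower semicontinuous function of $Z$, so $E_c$ is lower semicontinuous under uniform convergence.

For $\eta\in H^1_0(0,1)$, let $M_\pm(s)$ be the maximum of $\eta^\pm(y)$ over $|y-s|\le\|\eta\|_\infty$. If $r$ lies between $\rho(t\pm)$, then $\Pi(y,t,r)$ is nonnegative and at most $g\int|y-s|\,d\nu(s)$, where the integral is over the closed interval between $t$ and $y$. By Fubini's theorem, for any such choice of $r=r(y)$,
\begin{equation}\label{Pi bound}
0\le\int_0^1\Pi(y,y-\eta,r)\,dy\le\frac g2\int(M_+^2+M_-^2)\,d\nu\le C\|\eta'\|_{L^2}^2.
\end{equation}
In particular $c_*$ is finite. Moreover, for each $c_1>\sup U$ there is a $\gamma>0$ with
\begin{equation}\label{monotone c}
a_{c'}-a_c\ge2\gamma(c'-c)\qquad\text{for }c'\ge c\ge c_1.
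\end{equation}
It follows that $E_c$ takes negative values when $c_0<c<c_*$, that $E_{c_*}\ge0$ when $c_*>c_0$, and that
\begin{equation}\label{above}
E_c>0\quad\text{on }\X\setminus\{y\}\qquad\text{when }c>c_*.
\end{equation}

\begin{lemma}[Flow force]\label{flow force}
Every monotone wave satisfies
\begin{equation}\label{ff}
\int_0^1\Big[\frac\alpha2\eta_y^2-\Pi(y,Y,\varrho)\Big]dy=T(x)\qquad\text{for almost every }x.
\end{equation}
If it is a bore, or a solitary wave that is $C^1$ near almost every point of its crest line, then its end state has $E_c(V)\le0$.
\end{lemma}

\begin{proof}
The horizontal momentum equation is $\partial_x(P+\psi_y^2)=\partial_y(\psi_x\psi_y)$. By monotonicity and Lipschitz continuity, $\int_\R|\psi_x|\,dx\le Cy(1-y)$. Cutting off near the walls, we may therefore test the equation with functions of $x$ alone, and so $\int_0^1(P+\psi_y^2)\,dy$ is constant. Now
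\[
P+\psi_y^2=\tfrac12\alpha\eta_y^2-\Pi(y,Y,\varrho)-\tfrac12\psi_x^2+\alpha Y_y+\bar p(y),
\]
so the two sides of \eqref{ff} differ by a constant. Both are integrable on $(-\infty,0)$ by \eqref{Pi bound}, and hence the constant is zero.

Thus $E_c(Y(x))\le T(x)$ almost everywhere. For a bore, $\int_\R T\,dx\le C\iint|\psi_x|<\infty$. For a solitary wave as in the statement, $T(x)\to0$ as $x\to\ell$ by evenness and dominated convergence. In both cases lower semicontinuity gives $E_c(V)\le0$.
\end{proof}

\subsection{The regularized problems}

Fix a mollifier $\phi\ge0$ supported in $(-1,1)$, and for $f=a_c$ or $f=\rho$ put
\[
f^n(t):=\int f\Big(t+\frac{4t-2-s}n\Big)\phi(s)\,ds.
\]
These functions are smooth, and they are constant in neighborhoods of $(-\infty,0]$ and $[1,\infty)$. They obey the same bounds on their values and variations as $a_c$ and $\rho$, as well as \eqref{monotone c}, and $\rho^n$ is nonincreasing. Since both are averaged with the same kernel,
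\begin{equation}\label{graph}
\operatorname{dist}\big((a^n_{c_n},\rho^n)(t_n),\,\Sigma_c(t)\big)\to0
\qquad\text{whenever }t_n\to t,\ c_n\to c.
\end{equation}
The \emph{$n$-th problem} is the Euler problem with upstream density $\rho^n$ and relative velocity $-(a_c^n/\rho^n)^{1/2}$. Its flow force is denoted $E^n_c$. Both \eqref{Pi bound} and Lemma~\ref{flow force} apply to it. When working with this problem we usually drop the indices from $a$, $\rho$, $\bar p$, $\nu$, and $\Psi$.

Define $G$ by
\[
G(y,\Psi(t)):=\tfrac12a(t)+\bar p(t)-g\rho(t)(y-t),
\]
so that $P=G(y,\psi)-\frac12|\nabla\psi|^2$. The $t$ derivative of the right side is $\frac12a'-g\rho'(y-t)$. Hence $G_\psi=0$ for $\psi\le0$, and
\begin{equation}\label{G bounds}
|G|+|G_y|\le C,\qquad \int_\R\sup_y|G_\psi(y,s)|\,ds\le C,
\end{equation}
uniformly in $n$ and locally uniformly in $c$. A direct computation shows that \eqref{euler} follows from Yih's form of the Dubreil-Jacotin--Long equation,
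\begin{equation}\label{yih}
\Delta\psi=G_\psi(y,\psi).
\end{equation}
Both $0$ and $\Psi(y)$ solve \eqref{yih}. Computing the second variation of $E^n_c$ at $Z=y$ from \eqref{E psi} and from \eqref{def E}, we find that
\begin{equation}\label{second variation}
\int_0^1\big((\varphi')^2+G_{\psi\psi}(y,\Psi)\varphi^2\big)dy=\int_0^1a\,(w')^2\,dy-g\int w^2\,d\nu
\qquad\text{for }\varphi=\sqrt a\,w\in H_0^1.
\end{equation}

A \emph{classical wave} is a smooth monotone wave for the $n$-th problem that solves \eqref{yih}. By the strong maximum principle and the Hopf lemma, it satisfies
\begin{equation}\label{strict}
0<\psi<\Psi(y)\ \text{ in }\Omega,\qquad \psi_y>0\ \text{ on }\partial\Omega,\qquad \psi_x<0\ \text{ in }\Omega\cap\{x<\ell\}.
\end{equation}

\begin{definition}[Admissible waves]\label{def admissible}
A monotone wave $Y$ with parameters $(c,\ell)$ is \emph{admissible} if, along a sequence $n\to\infty$, the $n$-th problem has classical waves $Y_n$ with $(c_n,\ell_n)\to(c,\ell)$ and $Y_n\to Y$ locally uniformly.
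\end{definition}

\subsection{Uniform properties of the flow force}

\begin{lemma}[Coercivity]\label{coercive}
For each $c_1>c_0$ there exist $\delta,\kappa>0$ such that, for all large $n$ and all $c\ge c_1$,
\[
E^n_c(y-\eta)\ge\kappa\|\eta'\|_{L^2}^2\qquad\text{whenever }\eta\in H^1_0(0,1),\ \|\eta\|_\infty\le2\delta.
\]
No sign is required of $\eta$.
\end{lemma}

\begin{proof}
Fix $c'\in(c_0,c_1)$. By \eqref{monotone c}, it suffices to show that
\[
\liminf_{k\to\infty}\ \|\eta_k'\|_{L^2}^{-2}\,E^{n_k}_{c'}(y-\eta_k)\ge0
\]
whenever $n_k\to\infty$ and $0<\|\eta_k\|_\infty\to0$. We may assume that $w_k:=\eta_k/\|\eta_k'\|_{L^2}$ converges to some $w$, weakly in $H^1_0$ and uniformly. By \eqref{graph}, $a^{n_k}_{c'}(y-\eta_k)\to a_{c'}$ boundedly and almost everywhere. Therefore
\[
\liminf\int_0^1a^{n_k}_{c'}(y-\eta_k)\,(w_k')^2\,dy\ge\int_0^1a_{c'}(w')^2\,dy.
\]
The functions $M_\pm$ of $\eta_k$, divided by $\|\eta_k'\|_{L^2}$, tend uniformly to $w^\pm$, and $-d\rho^{n_k}\rightharpoonup\nu$. By \eqref{Pi bound}, the upper limit of the normalized potential energy is at most $\frac g2\int w^2d\nu$. The claim follows because $c'>c_0$.
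\end{proof}

\begin{lemma}[Convergence]\label{gamma}
Let $c>\sup U$.
\begin{enumerate}[label=\rm(\alph*)]
\item\label{gamma inf} Suppose that $c_n\to c$, $Z_n\in\X$, and $E^n_{c_n}(Z_n)\le0$ along a sequence $n\to\infty$. Then a subsequence converges uniformly to some $Z\in\X$ with $E_c(Z)\le0$.
\item\label{gamma sup} If $\inf_\X E_c<0$, there is a $\tilde Z\in\X$ with $E^n_c(\tilde Z)<0$ for all large $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
In \ref{gamma inf}, the $Z_n$ are bounded in $H^1$ because $\Pi$ is bounded. The conclusion follows from \eqref{E psi}, \eqref{graph}, and Fatou's lemma.

For \ref{gamma sup}, let $E_c(Z)<0$. At each $y$, the minimum in \eqref{def E} is attained at one of the endpoints $(a_c,\rho)(Z(y)\pm)$. Choose a smooth function $\sigma$, with $|\sigma|\le1$ and $\sigma\ne0$ almost everywhere, whose sign selects a minimizing endpoint outside a set of small measure. If this measure is small enough, the integral \eqref{def E} evaluated at the selected endpoints is still negative. Put
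\[
Z_\eps:=Z+\eps\sigma Z\,(y-Z)\in\X,\qquad 0<\eps<1.
\]
The profiles have countably many jumps, and $0$ is not one of them. By Fubini's theorem, almost every $\eps$ has the property that $Z_\eps(y)$ is a point of continuity for almost every $y$. For these $\eps$, dominated convergence gives $E^n_c(Z_\eps)\to E_c(Z_\eps)$. As $\eps\to0$, the number $E_c(Z_\eps)$ tends to the negative integral above. So we may take $\tilde Z=Z_\eps$.
\end{proof}

Once $c_1>c_0$ is fixed, we call a wave \emph{normalized} if
\begin{equation}\label{normalized}
\ell\ge0\qquad\text{and}\qquad \delta/2\le\max_y\eta(0,y)\le2\delta.
\end{equation}
By Lemmas~\ref{flow force} and \ref{coercive}, a classical wave with $c\ge c_1$ and $n$ large has $\max(y-V)>2\delta$. It can therefore be normalized by a translation.

\section{Uniform estimates}\label{estimates section}

In this section $c$ ranges over a compact subset of $(\sup U,\infty)$, and constants are independent of $n$.

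\subsection{Velocity bounds}

For a classical wave, write $(v_1,v_2):=(\psi_y,-\psi_x)=q(\cos\theta,\sin\theta)$. The angle $\theta$ is locally defined where $q>0$, and $q^2\nabla\theta=v_1\nabla v_2-v_2\nabla v_1$. Since $\nabla\cdot v=0$ and $v\cdot\nabla v=-\nabla P-g\varrho\,\ey$, we obtain
\begin{equation}\label{CR}
\nabla P+g\varrho\,\ey=q^2(\theta_y,-\theta_x).
\end{equation}
No derivative of the profiles appears in this identity.

\begin{theorem}[Velocity bound]\label{velocity}
Every classical wave satisfies $\|\nabla\psi\|_{L^\infty(\Omega)}\le C$, where $C$ depends only on $\sup a$ and $g\sup\rho$.
\end{theorem}

\begin{proof}
Let $\Lambda:=\sup q<\infty$. By \eqref{E psi} and \eqref{ff}, we have $\int_0^1\psi_y^2\,dy\le C+\int_0^1\psi_x^2\,dy$. By monotonicity, $\iint_\Omega\psi_x^2\le\Lambda\iint_\Omega|\psi_x|\le C\Lambda$. Hence, for $Q_r:=(x_0-r,x_0+r)\times(0,1)$ and any $x_0$,
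\begin{equation}\label{L2 q}
\iint_{Q_2}q^2\le C(1+\Lambda).
\end{equation}

Put $w:=-P=\frac12q^2-G$ and $K:=1+2\sup|G|$. On $\{w\ge K\}$ we have $w\le q^2\le3w$. By \eqref{CR}, the field $q^{-2}(\nabla w-g\varrho\,\ey)$ is divergence free near this set. It is tangent to the walls because $\theta_x=0$ there. Let $k\ge K$, let $\chi=\chi(x)$ be a cutoff function, and set $\varphi:=(w-k)^+\chi^2$. Integrating the field against $\nabla(w\varphi)$ gives
\[
\iint\frac w{q^2}(\nabla w-g\varrho\,\ey)\cdot\nabla\varphi
=-\iint\frac{|\nabla w|^2-g\varrho\,w_y}{q^2}\,\varphi\le C\iint\varphi.
\]
The coefficient $w/q^2$ lies in $[\frac13,1]$. By Young's inequality, $w$ satisfies \eqref{DG}. Lemma~\ref{de giorgi} and \eqref{L2 q} now yield
\[
\sup_{Q_1}w\le C\big(1+\|q^2\|_{L^2(Q_2)}\big)\le C(1+\Lambda^{3/2}).
\]
Taking the supremum over $x_0$, we get $\Lambda^2\le C(1+\Lambda^{3/2})$.
\end{proof}

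\subsection{Compactness}

The equations are quadratic in $\nabla\psi$, so weak convergence is not enough to pass to the limit. Monotonicity controls $\psi_x$. The remaining possibility is a fine horizontal lamination in which $\psi_y$ changes sign rapidly.

\begin{lemma}[Strong convergence]\label{strong}
Let $Y_n$ be classical waves for the $n$-th problem, along a sequence $n\to\infty$, and let $Q=(x_1,x_2)\times(0,1)$ with $x_2<\liminf\ell_n$. Then $\nabla\psi_n$ has a subsequence that converges in $L^2(Q)$.
\end{lemma}

\begin{proof}
By Theorem~\ref{velocity}, we may assume that $\psi_n$ converges uniformly on $Q$. We drop the index $n$.

\emph{Step 1: the horizontal derivative.} By \eqref{strict}, $\theta$ is a smooth function on $\overline\Omega\cap\{x<\ell\}$ that takes values in $[0,\pi)$ and vanishes on the walls. The curl of \eqref{CR} is
\[
\nabla\cdot(q^2\nabla\theta)=-g\varrho_x.
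\]
Since $\varrho$ is bounded and monotone in $x$, we have $\iint|\varrho_x|\le C$. Test with $\theta\chi^2$, where $\chi=\chi(x)$ equals $1$ on $(x_1,x_2)$ and is supported in $\{x<\ell\}$. This gives $\iint_Qq^2|\nabla\theta|^2\le C$, and by \eqref{CR}, $P$ is bounded in $H^1(Q)$.

If $\tau$ is the unit tangent to the streamlines, then $|D^2\psi\,\tau|=q|\nabla\theta|$. Hence $|D^2\psi|\le C(|\Delta\psi|+q|\nabla\theta|)$, and
\[
|\nabla(\psi_x^2)|\le C\big(|G_\psi(y,\psi)|\,|\psi_x|+q|\nabla\theta|\big).
\]
By \eqref{G bounds} and monotonicity, the first term has bounded integral on each horizontal line. Thus $\psi_x^2$ is bounded in $W^{1,1}(Q)$ and precompact in $L^1(Q)$. As $\psi_x\le0$, it follows that $\psi_x$ is precompact in $L^2(Q)$. We have also shown that
\begin{equation}\label{R}
R:=P+\tfrac12\psi_x^2=G(y,\psi)-\tfrac12\psi_y^2\quad\text{is bounded in }W^{1,1}(Q).
\end{equation}

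\emph{Step 2: the profiles on short intervals.} Fix $\eps>0$. For $b\in[0,1]$, the variation of $\frac12a_c-gb\rho$, formed with the original profiles, is dominated by one finite measure. On every sufficiently short interval this measure has mass less than $\eps$ once a single point is removed. On such an interval the function is a single step plus a function of oscillation at most $\eps$. A mollified step is monotone. Consequently there is an $r>0$ such that, for large $n$, the functions $f_b:=\frac12a^n_c-gb\rho^n$ satisfy
\begin{equation}\label{quasiconvex}
f_b(s_2)\le\max\{f_b(s_1),f_b(s_3)\}+\eps\qquad\text{whenever }s_1\le s_2\le s_3\le s_1+r.
\end{equation}

\emph{Step 3: the vertical derivative.} Fix $x\in(x_1,x_2)$. The functions $Y$ are uniformly Lipschitz. We can therefore divide $(0,1)$ into at most $C_\eps(1+\int_0^1|R_y|\,dy)$ intervals, on each of which $y$, $Y$, and $R$ vary by at most $\min\{\eps,r\}$. Let $I$ be one of them, and let $b$ be a value of $\eta$ on $I$. By \eqref{R} and the definition of $G$,
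\[
\tfrac12\psi_y^2=f_b(Y)+\mathrm{const}+O(\eps)\qquad\text{on }I.
\]
Suppose that $\psi_y$ vanishes at both ends of a subinterval of $I$ and nowhere inside it. Then $Y$ is monotone on this subinterval, and \eqref{quasiconvex} gives $\psi_y^2\le C_1\eps$ there, with $C_1$ independent of $\eps$.

Put $S(s):=\operatorname{sgn}(s)\,(s^2-C_1\eps)^+$. The Lipschitz function $S(\psi_y)$ then vanishes on $I$ outside at most two subintervals, on each of which $\psi$ is monotone. On these we have
\[
|\partial_yS(\psi_y)|\le2\big(|G_\psi|\,|\psi_y|+|G_y|+|R_y|\big),
\]
and the first term has bounded integral by \eqref{G bounds}. Summing over $I$, integrating in $x$, and using \eqref{R}, we find that $\iint_Q|\partial_yS(\psi_y)|\le C_\eps$.

Since $|s-s'|^2\le2|S(s)-S(s')|+4C_1\eps$, it follows that for all large $n$ and all $h\in(0,1)$,
\[
\iint_{Q\cap\{y<1-h\}}\Big|\psi_y-\frac{\psi(x,y+h)-\psi(x,y)}h\Big|^2\le C\eps+C_\eps h.
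\]
For fixed $h$ the difference quotients converge uniformly, and the omitted strip contributes at most $Ch$ to $\iint\psi_y^2$. Choosing first $\eps$ and then $h$ small shows that $\psi_y$ is Cauchy in $L^2(Q)$.
\end{proof}

\begin{theorem}[Compactness]\label{compact}
Let $c_1>c_0$, and let $Y_n$ be normalized classical waves for the $n$-th problem, along a sequence $n\to\infty$, with speeds $c_1\le c_n\to c$. Then, along a subsequence, $\ell_n\to\ell\in[0,\infty]$ and $Y_n$ converges locally uniformly to an admissible monotone wave $Y$ with parameters $(c,\ell)$. Moreover $\nabla\psi_n\to\nabla\psi$ in $L^2_{\mathrm{loc}}(\overline\Omega)$.
\end{theorem}

\begin{proof}
Theorem~\ref{velocity} gives a Lipschitz limit $Y$ with the required monotonicity and symmetry. It is nontrivial by \eqref{normalized}. Strong convergence holds to the left of the crest line by Lemma~\ref{strong}. It then holds everywhere, by evenness and the uniform bound.

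Let $(\alpha,\varrho)$ be a weak-$*$ limit of $(a^n_{c_n},\rho^n)(Y_n)$. By \eqref{graph} and convexity, $(\alpha,\varrho)\in\Sigma_c(Y)$ almost everywhere. The pressure is affine in this pair, so the momentum equation passes to the limit. The other conditions in \eqref{euler} follow from the form of $\uu$. Finally, for $x<0$, Lemmas~\ref{flow force} and \ref{coercive} give $\kappa\int_0^1(\partial_y\eta_n)^2dy\le T_n(x)$, while $\int_\R T_n\,dx\le C$ by Theorem~\ref{velocity} and monotonicity. Hence $\nabla\eta$ is square integrable on $\{x<0\}$.
\end{proof}

\section{Existence at prescribed speed}\label{existence section}

Assume that $c_*>c_0$, and fix $c_1\in(c_0,c_*)$. For $n$ large and $c\ge c_1$, let
\[
\A^n_c:=\{Z\in\X\setminus\{y\}:E^n_c(Z)\le0\},\qquad c^n_*:=\sup\{c\ge c_1:\A^n_c\ne\emptyset\}.
\]
These sets decrease with $c$ and are bounded in $H^1$. By Lemma~\ref{coercive}, their elements satisfy $\max(y-Z)>2\delta$. Thus $\A^n_c$ is a compact subset of $L^2(0,1)$ that does not contain $y$. Lemma~\ref{gamma} and \eqref{above} show that
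\begin{equation}\label{cn}
c^n_*\to c_*\qquad\text{as }n\to\infty.
\end{equation}

\subsection{Solitary waves for the regularized problems}

In this subsection $n$ is fixed and omitted, and $c\in(c_1,c^n_*)$. Let $\Omega_-:=(-\infty,0)\times(0,1)$. A \emph{path} is a function $Y$ on $\Omega_-$ such that $\eta=y-Y$ lies in $H^1(\Omega_-)$ and vanishes on the walls, $0\le Y\le y$, and $Y(0)\in\A_c$. Define
\[
m(c):=\inf_{\text{paths}}\ \int_{-\infty}^0\big(T(x)+E_c(Y(x))^+\big)\,dx.
\]
The function $m$ is nondecreasing. The path $y-e^x(y-Z)$ shows that
\begin{equation}\label{m bound}
m(c)\le C\|y-Z\|_{H^1}^2\qquad\text{for every }Z\in\A_c,
\end{equation}
with $C$ independent of $n$. We also use the action without the positive part,
\[
J_c(Y;x_1,x_2):=\int_{x_1}^{x_2}\big(T+E_c(Y(x))\big)dx
=\int_{x_1}^{x_2}\!\!\int_0^1\Big(\frac12a(Y)|\nabla\eta|^2-\Pi(y,Y,\rho(Y))\Big)dy\,dx.
\]
On a bounded interval, it differs by a constant from $\iint(\frac12|\nabla\psi|^2+G(y,\psi))$.

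Along a path, $x\mapsto Y(x)$ is continuous into $L^2$ and tends to $y$ as $x\to-\infty$. There is therefore a first time at which it meets $\A_c$, and $E_c(Y(x))\ge0$ for almost every earlier $x$. To \emph{cut} a path is to discard the part after this time and translate the rest so that it ends at $x=0$.

\begin{lemma}[Minimizers]\label{minimizer}
If $m$ is differentiable at $c$, then $m(c)$ is attained by a path $Y$ with $Y(x)\notin\A_c$ for $x<0$ and
\begin{equation}\label{energy bound}
\gamma\iint_{\Omega_-}|\nabla\eta|^2\le m'(c)+1,
\end{equation}
where $\gamma$ is the constant in \eqref{monotone c}.
\end{lemma}

\begin{proof}
Let $\eps_k\downarrow0$. Choose a path for the speed $c+\eps_k$ that comes within $\eps_k$ of $m(c+\eps_k)$. It ends in $\A_{c+\eps_k}\subset\A_c$. Cut it where it first meets $\A_c$, and call the result $Y_k$. By \eqref{monotone c},
\[
m(c)\le J_c(Y_k;-\infty,0)\le m(c+\eps_k)+\eps_k-\gamma\eps_k\iint_{\Omega_-}|\nabla\eta_k|^2.
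\]
So $Y_k$ is a minimizing sequence for $m(c)$, and it satisfies \eqref{energy bound} up to $o(1)$. Along a subsequence, $\eta_k\rightharpoonup\eta$ in $H^1(\Omega_-)$, and then $Y_k(x)\to Y(x)$ in $L^2$ for every $x\le0$. In particular $Y(0)\in\A_c$. The term $\int T$ is weakly lower semicontinuous, and Fatou's lemma applies to $\int E_c^+$. Hence $Y$ is a minimizer, and it remains one after being cut.
\end{proof}

\begin{lemma}[Local minimality]\label{local}
Let $Y$ be given by Lemma~\ref{minimizer}, and suppose that $x_1<x_2<0$ satisfy
\begin{equation}\label{window}
g\rho(0)\,(x_2-x_1)\le\int_{x_2}^0T\,dx.
\end{equation}
Then $J_c(Y;x_1,x_2)\le J_c(Z;x_1,x_2)$ for every $Z\in Y+H^1_0((x_1,x_2)\times(0,1))$ with $Z\le y+2\delta$.
\end{lemma}

\begin{proof}
The integrand of $J_c$ vanishes where $Z=y$, so $J_c(Z)=J_c(\min\{Z,y\})+J_c(\max\{Z,y\})$. The last term is nonnegative by Lemma~\ref{coercive}. Also, replacing $Z$ by $Z^+$ does not increase $J_c$, because $G_\psi=0$ for $\psi\le0$. We may therefore assume that $0\le Z\le y$.

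Extend $Z$ by $Y$ to a path. We must show that $J_c(Z;-\infty,0)\ge m(c)$. This is clear if $Z$ does not meet $\A_c$ before $x=0$. Otherwise it first does so at some $x'\in(x_1,x_2)$. Since $E_c\ge-g\rho(0)$ on $\X$, splitting the integral at $x'$ and $x_2$ gives
\[
J_c(Z;-\infty,0)\ge m(c)-g\rho(0)(x_2-x')+\int_{x_2}^0T\,dx\ge m(c).\qedhere
\]
\end{proof}

\begin{lemma}[Solitary waves]\label{solitary}
The even extension of the path in Lemma~\ref{minimizer} is a classical solitary wave.
\end{lemma}

\begin{proof}
The right side of \eqref{window} is positive for each $x_2<0$, because $Y(x_2)\ne Y(0)$. Hence every $x<0$ lies in an interval to which Lemma~\ref{local} applies. So $\psi$ solves \eqref{yih} in $\Omega_-$, and it is smooth up to the walls. Differentiation shows that $E_c(Y(x))-T(x)$ is constant. Being integrable, it is zero.

Next consider the line $x=0$. The trace of $\psi-\Psi$ there lies in $H^1_0(0,1)$. Its harmonic extension $\sum b_ke^{k\pi x}\sin k\pi y$ is continuous from $(-\infty,0]$ into $H_0^1(0,1)$. The difference between $\psi-\Psi$ and this extension vanishes on $\partial\Omega_-$ and has bounded Laplacian. By odd reflection it is $C^1$ up to the boundary. Therefore $Y(x)\to Y(0)$ in $H^1$, and
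\[
0\le T(x)=E_c(Y(x))\longrightarrow E_c(Y(0))\le0\qquad\text{as }x\to0.
\]
Thus $\psi_x(x,\cdot)\to0$ in $L^2$. The even extension is then a weak solution of \eqref{yih} in $\Omega$, and so it is smooth with bounded derivatives.

Monotonicity follows from the method of moving planes \cite{BN}. The function $w:=\Psi-\psi\in H^1_0(\Omega)$ is positive by the strong maximum principle. For $\mu\le0$, let $d_\mu:=w(x,y)-w(2\mu-x,y)$ on $\{x<\mu\}$. It solves $\Delta d_\mu=Wd_\mu$ with $W$ bounded, and $|W-G_{\psi\psi}(y,\Psi)|\le Cw$ where $d_\mu>0$. The form \eqref{second variation} is coercive by Lemma~\ref{coercive}. Testing with $d_\mu^+$ and using the embedding $H^1\subset L^4$, we get
\[
\|d_\mu^+\|_{H^1}^2\le C\|w\one_{\{d_\mu>0\}}\|_{L^2}\|d_\mu^+\|_{H^1}^2,
\]
where $C$ may depend on $n$. So $d_\mu\le0$ whenever $\|w\one_{\{d_\mu>0\}}\|_{L^2}$ is small, and in particular when $\mu$ is very negative. The set of $\mu<0$ with $d_\mu\le0$ is relatively closed. For such a $\mu$ we cannot have $d_\mu\equiv0$, since $w$ would have two axes of symmetry and be periodic. Hence $d_\mu<0$, and by dominated convergence the smallness condition holds for nearby $\mu$. The set is therefore all of $(-\infty,0)$, which gives $\psi_x\le0$ for $x<0$.
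\end{proof}

We refer to the normalized translates of these waves as \emph{minimizing waves}. They exist for almost every $c\in(c_1,c^n_*)$.

\begin{lemma}[Large width]\label{wide}
For fixed $n$, the minimizing waves satisfy $\ell\to\infty$ as $c\uparrow c^n_*$.
\end{lemma}

\begin{proof}
Suppose not. By Schauder estimates and the upstream bound in the proof of Theorem~\ref{compact}, a sequence of them converges to a classical solitary wave with speed $c=c^n_*$. Its end state $V$ has $E_c(V)=0$. On the other hand $E_c\ge0$ on $\X$, since this is true at all greater speeds. So $V$ is a minimizer, and the constraints are inactive by \eqref{strict}. Its Euler--Lagrange equation says that $\psi_{yy}=G_\psi(y,\psi)$ on the crest line, and hence $\psi_{xx}=0$ there. This contradicts the Hopf lemma for $\psi_x$.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
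For parts \ref{main all}--\ref{main bore} we may assume that $c_*>c_0$. Recall that $c_1\in(c_0,c_*)$ is arbitrary.

If $c\in(c_1,c_*)$, then by \eqref{cn} there are minimizing waves $Y_n$ with speeds $c_n\to c$. Theorem~\ref{compact} gives an admissible wave with speed $c$. If $c=c_*$, use Lemma~\ref{wide} to choose $Y_n$ with $|c_n-c^n_*|<1/n$ and $\ell_n>n$. The limit is then a bore. Its end state minimizes $E_{c_*}$, by Lemma~\ref{flow force} and the fact that $E_{c_*}\ge0$. This proves \ref{main all} and \ref{main bore}.

For \ref{main solitary}, let $c_2\in(c_1,c_*)$, and write $m_n$ for the function $m$ of the $n$-th problem. By Lemma~\ref{gamma}\ref{gamma sup} and \eqref{m bound},
\[
\int_{c_1}^{c_2}m_n'(c)\,dc\le m_n(c_2)\le C\qquad\text{for all large }n.
\]
At almost every $c\in(c_1,c_2)$, all of these functions are differentiable, and $\liminf m_n'(c)<\infty$ by Fatou's lemma. For such a $c$, \eqref{energy bound} bounds $\iint|\nabla\eta_n|^2$ along a subsequence. By \eqref{normalized} and monotonicity, this integral is at least $\delta^2\ell_n/4$. So $\ell_n$ is bounded, and the limit in Theorem~\ref{compact} is a solitary wave.

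It remains to prove \ref{main sharp}. Its last sentence follows from Lemma~\ref{flow force} and \eqref{above}. Now let $Y=\lim Y_n$ be admissible. The end states satisfy $E^n_{c_n}(V_n)\le0$ and $V_n\le Y_n$. By Lemma~\ref{gamma}\ref{gamma inf}, they have a limit point $Z\le Y$ with $E_c(Z)\le0$. Since $Z\not\equiv y$, we conclude from \eqref{above} that $c\le c_*$.

For the lower bound, fix $n$. The positive function $\Psi-\psi_n$ solves an equation $\Delta w=Ww$, where $W\to G_{\psi\psi}(y,\Psi)$ uniformly as $x\to-\infty$. The existence of a positive solution implies that $\iint(|\nabla\zeta|^2+W\zeta^2)\ge0$ for all $\zeta\in C_c^\infty(\Omega)$. Take $\zeta=\chi(x)\varphi(y)$, with $\chi$ slowly varying and supported far upstream. This shows that the form \eqref{second variation} is nonnegative. Letting $n\to\infty$ gives $c\ge c_0$.
\end{proof}

\section{Piecewise smooth and layered fluids}\label{layered section}

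\subsection{Broadening}

Let the profiles be piecewise smooth. The mollified profiles converge smoothly inside each layer. An admissible wave is therefore a smooth solution of \eqref{yih}, with $G$ formed from the original profiles, on each open set $\{t_{j-1}<Y<t_j\}$. Because $Y$ is Lipschitz, the last of these sets contains a strip $\Omega^{\mathrm{top}}:=\R\times(1-\eps,1)$.

\begin{lemma}[Strict monotonicity near the lid]\label{lid}
Every admissible wave has $\psi_x<0$ in $\Omega^{\mathrm{top}}\cap\{x<\ell\}$.
\end{lemma}

\begin{proof}
If not, then $\psi_x\equiv0$ there by the strong maximum principle, and so $Y=y$ in $\Omega^{\mathrm{top}}$. Let $s$ be the least number such that $Y=y$ for $y\ge s$. Then $s>0$, because the wave is nontrivial.

In a thin strip below $y=s$, the values of $Y$ lie in a single layer. There $\Psi-\psi$ is a nonnegative, nontrivial solution of a linear elliptic equation. It vanishes on $y=s$ and is $C^1$ up to that line. By the Hopf lemma, $\psi_y(x,s-)^2>a_c(s-)$, which means that $P(x,s-)<\bar p(s)=P(x,s+)$. But $\psi_x=0$ on $y=s$, so the vertical momentum equation does not allow $P$ to jump across this line.
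\end{proof}

\begin{proof}[Proof of Theorem~\ref{broadening}]
Fix $c_1\in(c_0,c_*)$. For large $k$, the wave $Y^k$ has amplitude at least $2\delta$, since its classical approximations do. Translate it so that $\ell^k>0$ and $\max_y\eta^k(0,y)=\delta$. Choose a classical approximation with $n\ge k$ whose speed, crest position, and values on $\{|x|\le k\}$ are within $1/k$ of those of $Y^k$. These approximations are eventually normalized. By Theorem~\ref{compact}, a subsequence of $Y^k$ converges to an admissible wave $Y$ with speed $c_*$, and $\ell^k\to\ell$.

Suppose that $\ell<\infty$. The end state $V$ has $E_{c_*}(V)\le0$ by Lemma~\ref{gamma}\ref{gamma inf}, so it minimizes $E_{c_*}$. By Lemma~\ref{lid}, we have $t_{N-1}<V<y$ on $(1-\eps,1)$. The Euler--Lagrange equation on this interval gives $\psi_{xx}(\ell,y)=0$. Together with Lemma~\ref{lid}, this contradicts the Hopf lemma. Hence $\ell=\infty$.
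\end{proof}

\subsection{Regularity of the interfaces}

From now on the fluid is layered, and $Y$ is a limit of minimizing waves $Y_n$, as in the proof of Theorem~\ref{main}. The function $\psi$ is harmonic wherever $Y\notin\{t_1,\dots,t_{N-1}\}$. In the $j$-th fluid, $G$ reduces to the affine function $G_j(y):=\frac12a_j+\bar p(t_j)-g\rho_j(y-t_j)$, and
\[
G_j(y)-G_{j+1}(y)=g(\rho_j-\rho_{j+1})(h_j-y).
\]

\begin{proof}[Proof of Theorem~\ref{layered}\ref{layered reg}]
Let $(x_0,y_0)\in\Omega$ be a point with $Y=t_j$, $1\le j\le N-1$, $y_0\ne h_j$, and $x_0\neq\ell$. By symmetry we may take $x_0<\ell$. Fix $x_0<x_3<x_4<\ell$. By Lemma~\ref{lid},
\[
\int_{x_3}^{x_4}T_n\,dx\longrightarrow\int_{x_3}^{x_4}T\,dx>0.
\]
So Lemma~\ref{local} applies to $Y_n$, for all large $n$, on a fixed interval around $x_0$.

Let $B$ be a small disk centered at $(x_0,y_0)$, and set $\beta:=|G_j-G_{j+1}|$, which is positive on $\overline B$. Define $u:=\pm(\psi-\Psi(t_j))$ and $u_n:=\pm(\psi_n-\Psi(t_j))$. The sign is chosen so that $\{u>0\}$ lies in the fluid with the larger value of $G$. We have $u_n\to u$ uniformly and in $H^1(B)$. The potentials $G(y,\psi_n)$ of the $n$-th problems converge weakly-$*$ to $\min\{G_j,G_{j+1}\}+\vartheta\beta$. Here $\vartheta\in[0,1]$ gives the position of $(\alpha,\varrho)$ on the segment $\Sigma_c(t_j)$, and $\vartheta\ge\one_{\{u>0\}}$.

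We claim that
\begin{equation}\label{ACF min}
\iint_B\Big(\frac12|\nabla u|^2+\vartheta\beta\Big)\le\iint_B\Big(\frac12|\nabla\tilde u|^2+\beta\one_{\{\tilde u>0\}}\Big)
\end{equation}
whenever $\tilde u\in H^1(B)$ agrees with $u$ outside a smaller concentric disk $B'$. By truncation we may assume that $|\tilde u|\le\max_B|u|$. Let $\chi\in C^\infty_c(B)$ be a cutoff function equal to $1$ on $B'$. If $B$ and $\eps>0$ are small, Lemma~\ref{local} allows us to compare $u_n$ with $\chi(\tilde u-\eps)+(1-\chi)u_n$. These competitors converge to $\tilde u-\eps\chi$, uniformly and in $H^1(B)$. On $B'\cap\{\tilde u\le0\}$ they are at most $-\eps$, so their potentials tend to $\min\{G_j,G_{j+1}\}$ there. Using \eqref{graph} on the rest of $B$, we see that the left side of \eqref{ACF min} is at most
\[
\iint_B\frac12|\nabla(\tilde u-\eps\chi)|^2+\iint_{B'}\beta\one_{\{\tilde u>0\}}+\iint_{B\setminus B'}\beta.
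\]
Sending $\eps\to0$ and then letting $B'$ increase to $B$ proves the claim.

The choice $\tilde u=u$ gives $\vartheta=\one_{\{u>0\}}$ almost everywhere. Thus the fluids do not mix, and their common boundary in $B$ is $\partial\{u>0\}$. Theorem~\ref{ACF theorem} now applies to $u$. Its jump condition is the continuity of $P=G-\frac12|\nabla\psi|^2$.
\end{proof}

\subsection{Conjugate flows}

\begin{proof}[Proof of Theorem~\ref{layered}\ref{layered finite}]
Suppose that $Y$ is a bore with end state $V$. We will show that $c$ belongs to a finite set.

The previous proof identifies the fluid at almost every point. It is fluid $j$ where $t_{j-1}<Y<t_j$. Where $Y=t_j$, it is whichever of fluids $j$ and $j+1$ has the smaller value of $G$ at that height. This label is monotone along horizontal lines, and so it has a limit $j(y)$ as $x\to\infty$. The gradients of the translates $\psi(\cdot+k,\cdot)$ converge in $L^2((0,1)^2)$ along a subsequence. To see this, approximate the $k$-th translate within $1/k$ by the same translate of a wave $Y_n$ with $n\ge k$ and $\ell_n>k+2$, and apply Lemma~\ref{strong}. We can therefore pass to the limit in \eqref{euler} and \eqref{ff}. The downstream pressure $G_{j(y)}(y)-\frac12a_{j(y)}(V')^2$ has bounded derivative, so it is continuous, and
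\begin{equation}\label{conjugate}
\mathcal E:=\int_0^1\Big[\frac12a_{j(y)}(V'-1)^2-\Pi(y,V,\rho_{j(y)})\Big]dy=0.
\end{equation}

By harmonicity, $V$ is affine on each component of $\{V\notin\{t_1,\dots,t_{N-1}\}\}$. On such a component it must pass from one level $t_j$ to an adjacent one. The number of components is therefore bounded, by Theorem~\ref{velocity}, uniformly for $c$ in a compact subset of $(\sup U,\infty)$. Between two components $V$ is equal to some $t_j$. There the label can change only at $y=h_j$, since the pressure is continuous.

So there are break points $0=b_0<\dots<b_k=1$, with $k$ bounded, such that on $(b_{i-1},b_i)$ the label is a constant $j_i$ and $V$ is affine. At each $b_i$ the value of $V$ is one of the levels $t_j$. Only finitely many patterns of labels and levels are possible. Fix one, and let $d_i:=V(b_i)-V(b_{i-1})$. As in \eqref{E psi},
\[
\mathcal E=\mathcal E(c,b)=\sum_{i=1}^k\Big[\frac{a_{j_i}d_i^2}{2(b_i-b_{i-1})}+\int_{b_{i-1}}^{b_i}G_{j_i}\,dy\Big]-\int_0^1(a_c+\bar p)\,dy.
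\]
This is a rational function of $c$ and $b=(b_1,\dots,b_{k-1})$. Its derivative in $b_i$ is $P(b_i-)-P(b_i+)=0$. Also $\partial_c\mathcal E>0$, by \eqref{conjugate} and the fact that $V\not\equiv y$. Hence $(c,b)$ lies in the semialgebraic set
\[
\{\mathcal E=0,\ \ \nabla_b\mathcal E=0,\ \ \partial_c\mathcal E>0\}.
\]
This set is a finite union of connected smooth manifolds \cite[Chapter~2]{BCR}. On each of them $0=d\mathcal E=\partial_c\mathcal E\,dc$, so $c$ is constant.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{two layers}]
Let $Z_h$ be the piecewise affine function through $(0,0)$, $(h,\lambda)$, and $(1,1)$, where $\lambda<h<1$. Then
\[
E_c(Z_h)=\frac{(h-\lambda)^2}2D(c,h),\qquad D(c,h):=c^2\Big(\frac{\rho_1}h+\frac{\rho_2}{1-h}\Big)-g(\rho_1-\rho_2).
\]
The long-wave speed is given by $D(c_0,\lambda)=0$. The function $D(c,\cdot)$ has a strict minimum at $\lambda_+$, and $D(c_{\mathrm b},\lambda_+)=0$. Therefore $0<c_0<c_{\mathrm b}\le c_*$, and Theorem~\ref{layered}\ref{layered finite} gives the first statement.

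For small $\lambda$, let $Z$ be the piecewise affine function through $(0,0)$, $(\sqrt\lambda,\lambda)$, $(\lambda_+,\lambda)$, and $(1,1)$. Evaluating \eqref{def E}, we find that
\[
\lim_{\lambda\to0}E_{c_{\mathrm b}}(Z)=\frac{\lambda_+^2}2D(c_{\mathrm b},\lambda_+)-(\rho_1-\rho_2)\int_0^{\lambda_+}\Big(\frac{c_{\mathrm b}^2}2-gy\Big)^+dy<0.
\]
Hence $c_*>c_{\mathrm b}$ when $\lambda$ is small.
\end{proof}

\appendix

\section{Quoted results}\label{quoted}

The first result is De Giorgi's local bound. The iteration in \cite[Theorem~4.1]{HL} applies as written, since the Sobolev inequality holds for functions that vanish on the vertical sides of a rectangle.

\begin{lemma}[De Giorgi]\label{de giorgi}
Let $Q_r=(-r,r)\times(0,1)$, $K\ge0$, and $w\in H^1(Q_2)$. Suppose that for all $k\ge K$ and all $\chi=\chi(x)\in C^1_c(-2,2)$,
\begin{equation}\label{DG}
\iint|\nabla(w-k)^+|^2\chi^2\le C_0\iint\big((w-k)^+\big)^2\big(\chi^2+(\chi')^2\big)+C_0\iint_{\{w>k\}}\chi^2.
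\end{equation}
Then $\sup_{Q_1}w\le K+C(1+\|w^+\|_{L^2(Q_2)})$, where $C$ depends only on $C_0$.
\end{lemma}

In the second, the $C^1$ regularity of the free boundary is due to Alt, Caffarelli, and Friedman \cite{ACF}. The improvement to $C^{1+\eps}$ is in \cite{Ca}, and higher regularity and analyticity are in \cite{DFS,KNS}.

\begin{theorem}[Two-phase minimizers]\label{ACF theorem}
Let $B\subset\R^2$ be a disk, and let $\beta$ be positive and real analytic on $\overline B$. Suppose that $u\in H^1(B)$ minimizes $\iint_B(\frac12|\nabla u|^2+\beta\one_{\{u>0\}})$ under compactly supported perturbations. Then $B\cap\partial\{u>0\}$ is locally a real-analytic arc. The function $u$ is harmonic off this set and analytic up to it from each side, and $|\nabla u^+|^2-|\nabla u^-|^2=2\beta$ along it.
\end{theorem}

\end{document}
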